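# Algebraic approximation of good minimal Kähler models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact Kähler klt space with semiample canonical class has arbitrarily small locally trivial deformations that are projective. This is Peternell's conjecture on the Kodaira problem for good minimal models, in every dimension and every Kodaira dimension. The theorem holds more generally for klt log Calabi–Yau fibrations over a projective base, and a resolution can be approximated at the same time. Granting the recently announced Kähler abundance theorem, Peternell's conjecture follows in full, and the bimeromorphic Kodaira problem has a positive answer for all non-uniruled compact Kähler manifolds.

## 1. Introduction

An *algebraic approximation* of a compact complex space $X$ is a deformation $\mathcal X\to (S,0)$ of $X$ such that $0$ lies in the closure of the set of points with projective fibre.

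Kodaira proved that every compact Kähler surface has one [Kod63]. Voisin gave counterexamples in each dimension $\ge4$, starting from blow-ups of tori [Voi04]. She also found uniruled Kähler manifolds of which no smooth bimeromorphic model has the homotopy type of a projective manifold [Voi06]. These examples leave open the following conjecture; see [HP18, §6.2], [Gra18] and [Lin17].

**Conjecture (Peternell).** Every minimal compact Kähler variety has an algebraic approximation.

Here *minimal* means that $X$ is $\mathbb Q$-factorial and terminal and that $K_X$ is nef. The conjecture is a principal intended application of the Kähler minimal model program. That program was established for threefolds by Höring–Peternell [HP16], with the contraction theorem completed in [DH23] and [HP24]. Hacon–Xie proved the contraction theorem in all dimensions [HX26].

### Previous results

Algebraic approximations were known to exist for:

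* compact Kähler threefolds (Lin [Lin17], after Graf [Gra18]);
* compact Kähler manifolds of algebraic dimension $\dim X-1$, and fibrations in abelian varieties over a curve (Lin [Lin18], [Lin16]);
* smooth Kähler torus fibrations over a projective base (Claudon–Höring–Lin [CHL19]);
* compact Kähler manifolds with hermitian semipositive anticanonical bundle (Cao [Cao15]);
* compact Kähler klt spaces with numerically trivial canonical class (Bakker–Guenancia–Lehn [BGL22]).

To our knowledge, for $n=\dim X\geq 4$ and $1\le\kappa(X)\le n-2$, the conjecture was open even for smooth $X$ with $K_X$ semiample.

### New results

A deformation is *locally trivial* if it is a product over the base locally on the total space.

**Theorem A.** *Let $X$ be a normal connected compact Kähler space, and let $\Delta$ be an effective $\mathbb Q$-divisor such that $(X,\Delta)$ is klt. Suppose that*
$$\mathcal O_X(m(K_X+\Delta))\simeq f^*L$$
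*for some $m\geq1$, some surjective holomorphic map $f:X\to B$ onto a projective variety, and some line bundle $L$ on $B$. This holds, for example, if $K_X+\Delta$ is semiample.*

*Then there exist a resolution $\pi:Y\to X$ with $Y$ Kähler, a ball $S\ni 0$, a locally trivial deformation $\mathcal X\to S$ of $X$, and a smooth deformation $\mathcal Y\to S$ of $Y$, such that:*

1. *$\pi$ and $f$ extend to holomorphic maps $\mathcal Y\to\mathcal X\to B\times S$ over $S$;*
2. *the points $s$ for which both $X_s$ and $Y_s$ are projective are dense in $S$.*

There is no hypothesis on the dimensions or on the singular fibres of $f$, and the general fibre need not be algebraic.

**Corollary B.**

1. *A compact Kähler manifold that has a good minimal model is bimeromorphic to a compact Kähler manifold with an algebraic approximation.*
2. *If $X$ is a compact Kähler manifold with $K_X$ semiample, then projective manifolds are dense in a neighbourhood of the origin of its Kuranishi space. In particular, $X$ is diffeomorphic to a projective manifold.*

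Theorem A and Corollary B are unconditional. The next corollary uses the following strong form of abundance.

> **(GZD)** Let $M$ be a compact Kähler manifold and $D$ a simple normal crossing $\mathbb Q$-divisor with coefficients in $[0,1]$, with $K_M+D$ pseudoeffective. Then on some Kähler modification, the pull-back of $K_M+D$ is $\mathbb Q$-linearly equivalent to the sum of a semiample $\mathbb Q$-line bundle and the negative part of its divisorial Zariski decomposition.

A proof of (GZD) has been announced in the preprints [OAI26]. We take the statement and its attribution from Li–Rao [LR26, Assumption 1.2 and §2.2]. We have not verified that proof, so we keep (GZD) as an explicit hypothesis.

**Corollary C.** *Assume (GZD).*

1. *If $(X,\Delta)$ is a compact Kähler klt pair with $K_X+\Delta$ nef, then $X$ has a locally trivial algebraic approximation. In particular, Peternell's conjecture holds.*
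2. *Every non-uniruled compact Kähler manifold is bimeromorphic to a compact Kähler manifold with an algebraic approximation.*
3. *Every compact Kähler manifold without rational curves, and in particular every aspherical one, has an algebraic approximation.*

By Voisin's examples, neither "non-uniruled" nor the bimeromorphic modification can be dropped in (2). Applied to the base of the maximal rationally connected fibration, (2) also recovers the statement that Kähler groups are projective. That statement was recently obtained by a different method in [PR26].

### The method

We deform $X$ over the fixed base $B$, using vector and bivector fields tangent to the fibres. There are three steps.

* In §3 we identify $R^qf_*\mathcal O_X$ with a sheaf of vertical $q$-vector fields on all of $B$, including the discriminant. We also show that all these fields commute for the Schouten bracket.
* In §§4–5 we reglue $X$ by fibrewise translations and by Hamiltonian flows. The Hamiltonians come from the differences of local Kähler potentials, and the Poisson structure is itself a deformation parameter. The obstructions lie in $H^2(X,\mathcal O_X)$. They can be represented by constants, which have trivial Hamiltonian flow.
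* In §6 we show that the resulting family has many projective fibres. It moves the Kähler class in all $(0,2)$-directions modulo those coming from $B$, and this is enough.

Several ideas come from elsewhere. The Bochner argument in §3 follows Enoki and Takegoshi [Tak95]. Regluing by translations goes back to Kodaira and is central to [CHL19] and [Lin18]. Hitchin showed that a Poisson structure and a Kähler class determine an unobstructed deformation of a manifold [Hit12]; see also [FM12]. The criterion in §6 is a relative form of the density criterion of Green and Buchdahl ([Voi02, II, §5.3.4], [Buc06]).

## 2. Set-up

Let $(X,\Delta)$ and $f$ be as in Theorem A. By Stein factorisation we may assume that $B$ is normal and $f_*\mathcal O_X=\mathcal O_B$. We may also assume $m\ge2$. Put $n=\dim X$ and $d=n-\dim B$, and fix a Kähler form $\omega$ on $X$.

We use three standard facts.

* Klt singularities are rational ([KM98, Theorem 5.22]; see [Fuj22] for the analytic setting).
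* Finite covers and projective modifications of compact Kähler spaces are Kähler [Var89].
* Reduced compact complex spaces have functorial projective resolutions, to which automorphisms and local holomorphic vector fields lift ([Kol07, Chapter 3], [GKK10, §4]).

The next lemma is also known (compare [Nam01]).

**Lemma 2.1.** *The map $H^2(X,\mathbb C)\to H^2(X,\mathcal O_X)$ is surjective.*

*Proof.* Let $\pi:Y\to X$ be a projective resolution. Since $R\pi_*\mathcal O_Y=\mathcal O_X$, the exponential sequence shows that $R^1\pi_*\mathbb Z=0$ and that $R^1\pi_*\mathcal O_Y^*\to R^2\pi_*\mathbb Z$ is onto.

Let $F$ be a reduced fibre of $\pi$. It is projective, and $H^2(F,\mathbb Q)$ is spanned by Chern classes of line bundles. Hence $H^2(F,\mathbb Q)$ is pure of type $(1,1)$, and it injects into the cohomology of a resolution $\widetilde F$ [Del74, 8.2.5].

Let $\zeta$ be a holomorphic $2$-form on $Y$. The class of $\bar\zeta$ on $\widetilde F$ has type $(0,2)$, so $[\bar\zeta]|_F=0$. By the Leray spectral sequence, $[\bar\zeta]$ comes from $H^2(X,\mathbb C)$. These classes fill $H^2(Y,\mathcal O_Y)=H^2(X,\mathcal O_X)$. ∎

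Fix a finite Stein open cover $(V_\mu)$ of $B$. Then fix a finite ordered Stein open cover $\mathfrak U=(U_i)$ of $X$, fine enough for the following to hold.

* **(U1)** On $U_i$ we have $\omega=\sqrt{-1}\,\partial\bar\partial\varphi_i$, and $\varphi_j-\varphi_i=a_{ij}+\bar a_{ij}$ with $a_{ij}\in\mathcal O_X(U_{ij})$.
* **(U2)** Every class in $H^2(X,\mathcal O_X)$ is represented by a locally constant Čech cocycle on $\mathfrak U$.
* **(U3)** Each $f(U_i)$ lies in a chosen member $V_{\mu(i)}$ of the cover of $B$.

Condition (U2) can be achieved by Lemma 2.1, since $H^2(X,\mathcal O_X)$ is finite-dimensional. Cochains are indexed by increasing tuples, and $\delta$ is the Čech differential.

The cochain $\delta a$ is holomorphic and purely imaginary, hence locally constant. Thus
$$\theta_{ij}=da_{ij}=\partial\varphi_j-\partial\varphi_i$$
is a cocycle of Kähler differentials. After pull-back to any complex manifold, its class is a fixed nonzero multiple of the Dolbeault class of the pull-back of $\omega$.

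A *$q$-vector field* on $X$ is a local section $P$ of $\mathcal Hom(\Omega_X^q,\mathcal O_X)$. By normality this is the same as a holomorphic $q$-vector field on the smooth locus. We use two conditions on $P$.

* $P$ is *vertical* if its contraction with $d(f^*b)$ vanishes for every local holomorphic function $b$ on $B$.
* $P$ is *logarithmic* along a divisor with reduced ideal $I$ if $P(dx\wedge\,\cdot\,)$ takes values in $I$ for every $x\in I$.

The second condition can be checked at general points of the divisor. Where the divisor is $\{x_1=0\}$, it says that $P$ has holomorphic coefficients in the frame $x_1\partial_{x_1},\partial_{x_2},\dots,\partial_{x_n}$.

Let $\mathcal V^q$ be the coherent sheaf of vertical $q$-vector fields that are logarithmic along $\Delta$, and put
$$\mathcal P^q=f_*\mathcal V^q .$$
The sheaves $\mathcal V^\bullet$ are closed under wedge product and under contraction with holomorphic $1$-forms. The sheaf $\mathcal V^1$ is closed under the Lie bracket.

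Contraction with $\theta^q$ defines an $\mathcal O_B$-linear map
$$\lambda_q:\mathcal P^q\to R^qf_*\mathcal O_X,\qquad
P\mapsto\big[P(\theta_{i_0i_1}\wedge\dots\wedge\theta_{i_{q-1}i_q})\big].$$

## 3. Vertical polyvector fields

**Theorem 3.1.**

1. *The map $\lambda_q$ is an isomorphism for every $q\ge1$.*
2. *If $U\subset B$ is open, $P\in\mathcal P^q(U)$ and $Q\in\mathcal P^{q'}(U)$, then the Schouten bracket $[P,Q]$ is zero.*

The proof converts polyvector fields into holomorphic forms on a smooth cover.

### 3.1. A cyclic cover

Choose an ample line bundle $H$ on $B$ with $H^m\otimes L^{-1}$ very ample. Let $D\subset X$ be the zero divisor of the pull-back of a general section of $H^m\otimes L^{-1}$. By Bertini's theorem on a log resolution, $D$ is reduced, it has no component in common with $\Delta$, and the pair
$$(X,\Delta'),\qquad \Delta'=\Delta+\tfrac1mD,$$
is klt.

Since $\mathcal O_X(m(K_X+\Delta'))\simeq f^*H^m$, there is a meromorphic $m$-canonical form $\tau$ with values in $f^*H^{-m}$ whose divisor is $-m\Delta'$. Let $p:X'\to X$ be the normalised cyclic cover obtained by extracting an $m$-th root of $\tau$. It may be disconnected. The group $G=\mu_m$ acts on $X'$ with quotient $X$, and $p$ is an étale $G$-torsor over
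$$X^\circ=X_{\rm reg}\setminus\operatorname{Supp}\Delta'.$$
The tautological root $\sigma$ is an $n$-form with values in $p^*f^*H^{-1}$. It has no zeros or poles over $X^\circ$, and $G$ acts on it through a character $\chi$.

Let $W\to X'$ be a $G$-equivariant projective resolution, and let $\eta$ be a $G$-invariant Kähler form on $W$. Write
$$\rho:W\to X,\qquad h=f\circ\rho:W\to B.$$
The klt condition says that $(\tau\wedge\bar\tau)^{1/m}$ has locally finite mass. So $\sigma$ is locally $L^2$ on $W$, and therefore holomorphic on $W$. A subscript $\chi$ will denote the $\chi$-eigensheaf.

**Lemma 3.2.** *Let $U\subset X$ be an open set on which $f^*H$ is trivialised, and let $0\le q\le n$. Then $P\mapsto P\lrcorner\,\sigma$ is a bijection from the $q$-vector fields on $U$ that are logarithmic along $\Delta'$ onto $H^0(\rho^{-1}U,\Omega_W^{n-q})_\chi$.*

*Proof.* Over $U\cap X^\circ$, every holomorphic $\chi$-eigenform is $u=P\lrcorner\,\sigma$ for a unique holomorphic $q$-vector field $P$. We first show that $u$ extends holomorphically to $(p^{-1}U)_{\rm reg}$ if and only if $P$ extends as a field logarithmic along $\Delta'$.

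By Hartogs' theorem it suffices to work at a general point of a component $\{x_1=0\}$ of $\Delta'$. Let $\varepsilon\in(0,1)$ be its coefficient. There $p$ is given by $x_1=z^e$, and
$$\sigma=(\text{unit})\cdot z^{c}\,\frac{dz}{z}\wedge dx_2\wedge\dots\wedge dx_n,\qquad c=e(1-\varepsilon)\in\mathbb Z,\quad 0<c<e.$$
Let $P_I$ be the coefficients of $P$ in the logarithmic frame. Since $x_1\partial_{x_1}=e^{-1}z\partial_z$, the coefficients of $u$ in the coframe $dz/z,dx_2,\dots,dx_n$ are unit multiples of
$$z^cP_I(z^e,x_2,\dots,x_n).$$
If $u$ is holomorphic, then $c<e$ forces the Laurent expansion of $P_I$ in $x_1$ to have no negative terms. Conversely, if all $P_I$ are holomorphic, then $u$ is holomorphic because $c\ge1$. In that case $P$ also lifts to a holomorphic $q$-vector field $P'$ on $p^{-1}U$.

It remains to extend such a form $u$ to $\rho^{-1}U$. We use the criterion of Kebekus–Schnell [KS21, Theorem 1.1]:

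> A holomorphic $k$-form $u$ on the smooth locus of a reduced complex space of pure dimension $n$ extends to a resolution if and only if $u\wedge\beta$ and $du\wedge\gamma$ do, for all local Kähler differentials $\beta$ and $\gamma$ of degrees $n-k$ and $n-k-1$.

In our case $u\wedge\beta=\pm P'(\beta)\,\sigma$, which is holomorphic on $W$. The form $du$ is again a holomorphic $\chi$-eigenform on $(p^{-1}U)_{\rm reg}$. By the first part it is the contraction of $\sigma$ with a logarithmic field, so the same argument applies to $du\wedge\gamma$. ∎

For $q=0$ the lemma gives $(\rho_*K_W)_\chi\simeq f^*H$. Grauert–Riemenschneider vanishing gives $R^j\rho_*K_W=0$ for $j>0$. Hence
$$(R^qh_*K_W)_\chi\simeq R^qf_*\mathcal O_X\otimes H. \tag{3.1}$$

Let $\mathcal Q^q\subset h_*\Omega_W^{n-q}$ be the subsheaf of forms $u$ such that $d(h^*b)\wedge u=0$ for all local holomorphic functions $b$ on $B$. For $u=P\lrcorner\,\sigma$, this condition says that $P$ is vertical. A vertical field is automatically logarithmic along $D$, because $D$ is reduced and its local equations come from $B$. Therefore Lemma 3.2 gives
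$$(\mathcal Q^q)_\chi\simeq\mathcal P^q\otimes H. \tag{3.2}$$

### 3.2. A surjection

**Lemma 3.3.** *There is a surjection of $\mathcal O_B$-modules $\mathcal P^q\to R^qf_*\mathcal O_X$.*

*Proof.* By (3.1) and (3.2), it suffices to show that the $G$-equivariant map
$$\mathcal Q^q\to R^qh_*K_W,\qquad u\mapsto[\eta^q\wedge u],$$
is surjective.

Choose a very ample line bundle $A$ on $B$ such that all the sheaves $R^jh_*K_W\otimes A$ are globally generated and have no higher cohomology. Then
$$H^q(W,K_W\otimes h^*A)=H^0(B,R^qh_*K_W\otimes A).$$
It is enough to show that every class in this space comes from $H^0(B,\mathcal Q^q\otimes A)$.

Give $h^*A$ the pull-back of the Fubini–Study metric, and let $w$ be a harmonic $h^*A$-valued $(n,q)$-form. Write $w=\eta^q\wedge u$, where $u$ is a smooth $(n-q,0)$-form. Then $u$ is a constant multiple of $*w$.

At a given point, choose an orthonormal coframe $dz_1,\dots,dz_n$ that diagonalises the curvature, with eigenvalues $\gamma_j\ge0$. Write $w=\sum_{|J|=q}w_J\,dz_1\wedge\dots\wedge dz_n\wedge d\bar z_J$. The Bochner–Kodaira–Nakano identity [Dem, Chapter VII] reads
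$$0=\|D'^*w\|^2+\int_W\sum_J\Big(\sum_{j\in J}\gamma_j\Big)|w_J|^2\,dV .$$
Both terms vanish. Since $D'^*=-*\bar\partial\,*$, the form $u$ is holomorphic. Moreover $w_J=0$ whenever $J$ contains an index $j$ with $\gamma_j>0$.

Now $u$ is a combination of the forms $w_J\,dz_{J^c}$. Hence $dz_j\wedge u=0$ whenever $\gamma_j>0$. These $dz_j$ span the annihilator of $\ker dh$, which contains every $d(h^*b)$. Thus $u\in H^0(B,\mathcal Q^q\otimes A)$. ∎

### 3.3. Proof of Theorem 3.1

Verticality gives $\mathcal P^q=0$ for $q>d$. In view of Lemma 3.3, we may assume $q\le d$.

Let $U\subset B$ be an open set on which $H$ is trivialised, and let $P\in\mathcal P^q(U)$. By (3.2), $u=P\lrcorner\,\sigma$ is a section of $\mathcal Q^q$ over $U$.

Let $U^\circ\subset U$ be the dense open set over which $B$ is smooth and $h$ is a submersion. In local coordinates $b_1,\dots,b_{n-d}$ on $U^\circ$ we can write
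$$u=db_1\wedge\dots\wedge db_{n-d}\wedge u',$$
where $u'$ is a relative holomorphic $(d-q)$-form. Its restriction $u'_b$ to a fibre $W_b$ is closed, because $W_b$ is a compact Kähler manifold. Hence $du=0$ over $U^\circ$, and so
$$d(P\lrcorner\,\sigma)=0\qquad\text{for all }P\in\mathcal P^q(U). \tag{3.3}$$

*Proof of (2).* The assertion is local on $B$, so we may assume that $H$ is trivial on $U$. Over $X^\circ$, define the divergence of a polyvector field by $(\operatorname{div}P)\lrcorner\,\sigma=d(P\lrcorner\,\sigma)$. Koszul's formula [Kos85], also known as the Tian–Todorov lemma, says that
$$[P,Q]=\pm\operatorname{div}(P\wedge Q)\pm(\operatorname{div}P)\wedge Q\pm P\wedge\operatorname{div}Q .$$
The fields $P$, $Q$ and $P\wedge Q$ all belong to $\mathcal P^\bullet(U)$. By (3.3), all three terms vanish. So $[P,Q]=0$ on a dense open set, and hence everywhere.

*Proof of (1).* We first show that $\lambda_q$ is injective. Suppose that the germ of $\lambda_q(P)$ at some point is zero. After shrinking $U$, the cocycle $P(\theta_{i_0i_1}\wedge\dots\wedge\theta_{i_{q-1}i_q})$ has trivial class in $H^q(f^{-1}U,\mathcal O_X)$. On $W$ we have
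$$\rho^*\big(P(\theta_{i_0i_1}\wedge\dots\wedge\theta_{i_{q-1}i_q})\big)\,\sigma
=\pm\rho^*(\theta_{i_0i_1}\wedge\dots\wedge\theta_{i_{q-1}i_q})\wedge u .$$
Thus $\rho^*\omega^q\wedge u$ has trivial class in $H^q(h^{-1}U,K_W)$.

Restrict to $W_b$ for $b\in U^\circ$, using $K_W|_{W_b}\simeq K_{W_b}$. We find that $\rho^*\omega^q\wedge u'_b$ is $\bar\partial$-exact on $W_b$. By Stokes' theorem,
$$\int_{W_b}(\sqrt{-1})^{(d-q)^2}\,\rho^*\omega^q\wedge u'_b\wedge\overline{u'_b}=0 .$$
The integrand is nonnegative. It is positive at every point over $X^\circ$ where $u'_b\ne0$, since $\rho^*\omega$ is a Kähler form there. So $u$ vanishes on a dense open set, and $P=0$.

Now compare Hilbert polynomials on the projective variety $B$. By Lemma 3.3, the Hilbert polynomial of $R^qf_*\mathcal O_X$ is at most that of $\mathcal P^q$ for large arguments. So the cokernel of the injection $\lambda_q$ has Hilbert polynomial zero, and it vanishes. ∎

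### 3.4. The first-order deformations

Put
$$E=H^1(B,\mathcal P^1)\oplus H^0(B,\mathcal P^2).$$
By (U3), a class $\xi\in H^1(B,\mathcal P^1)$ gives a cocycle $(\xi_{ij})$ of $\mathcal V^1$ on $\mathfrak U$. Here $\xi_{ij}$ is the restriction of a section of $\mathcal P^1$ over $V_{\mu(i)}\cap V_{\mu(j)}$. Define
$$\kappa:E\to H^1(X,\mathcal V^1),\qquad \kappa(\xi,\Pi)=\big[\xi_{ij}+\Pi(\theta_{ij}\wedge\,\cdot\,)\big].$$
For $v=[v_{ij}]\in H^1(X,\mathcal V^1)$, write $v\lrcorner\,\theta=[v_{ij}(\theta_{jk})]\in H^2(X,\mathcal O_X)$.

**Corollary 3.4.** $H^2(X,\mathcal O_X)=\kappa(E)\lrcorner\,\theta+f^*H^2(B,\mathcal O_B)$.

*Proof.* Consider the Leray filtration $F^2\subset F^1\subset F^0=H^2(X,\mathcal O_X)$. It satisfies
$$F^0/F^1\subset H^0(B,R^2f_*\mathcal O_X),\qquad F^1/F^2\subset H^1(B,R^1f_*\mathcal O_X),\qquad F^2=f^*H^2(B,\mathcal O_B).$$
The image of $\kappa(0,\Pi)\lrcorner\,\theta$ in $F^0/F^1$ is $\lambda_2(\Pi)$. By multiplicativity of the Leray spectral sequence, $\kappa(\xi,0)\lrcorner\,\theta$ lies in $F^1$, and its image in $F^1/F^2$ is $\pm\lambda_1(\xi)$. Since $\lambda_1$ and $\lambda_2$ are isomorphisms of sheaves, these images fill both graded pieces. ∎

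## 4. A formal deformation

We now integrate all directions in $E$ simultaneously. Choose bases of the two summands of $E$, and cocycles representing the basis of the first. Let $t_1,\dots,t_r$ be the corresponding coordinates on $E$. Put $R=\mathbb C[[t_1,\dots,t_r]]$, with maximal ideal $\mathfrak m$.

In this section $\xi_{ij}$ and $\Pi$ denote the universal cocycle and the universal bivector field. Both are linear in $t$.

**Proposition 4.1.** *There are $v_{ij}\in\mathcal V^1(U_{ij})[[t]]$ such that*
$$v_{ij}\equiv\xi_{ij}+\Pi(\theta_{ij}\wedge\,\cdot\,)\pmod{\mathfrak m^2},\qquad \exp(v_{ij})\exp(v_{jk})=\exp(v_{ik}).$$

*Proof.* On the sheaf $\mathcal A=\mathcal O_X[[t]]$, define the $R$-bilinear bracket
$$\{x,y\}=\Pi(dx\wedge dy).$$
By Theorem 3.1(2) we have $[\Pi,\Pi]=0$, so this is a Poisson bracket. It takes values in $\mathfrak m\mathcal A$. Therefore the Baker–Campbell–Hausdorff series
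$$x*y=x+y+\tfrac12\{x,y\}+\cdots$$
converges $\mathfrak m$-adically and makes $\mathcal A$ a sheaf of groups. With $\operatorname{ad}x=\{x,\cdot\}$, we have
$$\exp(\operatorname{ad}(x*y))=\exp(\operatorname{ad}x)\exp(\operatorname{ad}y).$$
Locally constant $R$-valued functions are central, and their $\operatorname{ad}$ is zero.

Put $\psi_{ij}=\exp(\xi_{ij})$. By Theorem 3.1(2), the fields $\xi_{ij}$ preserve $\Pi$ and commute with one another. So the $\psi_{ij}$ are Poisson automorphisms of $\mathcal A$, and $\psi_{ij}\psi_{jk}=\psi_{ik}$.

We construct $A_{ij}\in\mathcal A(U_{ij})$ with $A_{ij}\equiv a_{ij}\pmod{\mathfrak m}$, and a locally constant $R$-valued $2$-cocycle $C$, such that
$$A_{ij}*\psi_{ij}(A_{jk})=A_{ik}+C_{ijk}. \tag{4.1}$$

Modulo $\mathfrak m$, take $A=a$ and $C=\delta a$. Suppose that $A$ and the cocycle $C$ satisfy (4.1) modulo $\mathfrak m^N$, where $N\ge1$. Work modulo $\mathfrak m^{N+1}$, and write
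$$A_{ij}*\psi_{ij}(A_{jk})=A_{ik}+Z_{ijk},\qquad Z=C+e,$$
where $e$ is a holomorphic cochain that is homogeneous of degree $N$ in $t$.

Modulo $\mathfrak m^{N+1}$, each $Z_{ijk}$ is central and is fixed by all the $\psi$'s. Evaluating
$$A_{ij}*\psi_{ij}(A_{jk})*\psi_{ik}(A_{kl})$$
with its two bracketings gives
$$A_{il}+Z_{ikl}+Z_{ijk}=A_{il}+Z_{ijl}+Z_{jkl}.$$
Thus $\delta Z=0$. Since $\delta C=0$, we get $\delta e=0$.

The cover $\mathfrak U$ is Stein, so it computes $H^2(X,\mathcal O_X)$. By (U2) we can write
$$e=c+\delta b,$$
where $c$ is a locally constant $2$-cocycle, $b$ is a holomorphic $1$-cochain, and both are homogeneous of degree $N$. Then, modulo $\mathfrak m^{N+1}$,
$$(A_{ij}-b_{ij})*\psi_{ij}(A_{jk}-b_{jk})=(A_{ik}-b_{ik})+C_{ijk}+c_{ijk}.$$
So $A-b$ and $C+c$ satisfy (4.1) modulo $\mathfrak m^{N+1}$. Passing to the limit gives (4.1).

Set $g_{ij}=\exp(\operatorname{ad}A_{ij})\circ\psi_{ij}$. By (4.1),
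$$g_{ij}g_{jk}=\exp\big(\operatorname{ad}(A_{ij}*\psi_{ij}A_{jk})\big)\,\psi_{ik}=\exp(\operatorname{ad}A_{ik})\,\psi_{ik}=g_{ik}.$$
Both $\operatorname{ad}A_{ij}$ and $\xi_{ij}$ are power series without constant term, with coefficients in the Lie algebra $\mathcal V^1(U_{ij})$. By the Baker–Campbell–Hausdorff formula, the same is true of $v_{ij}=\log g_{ij}$. Its linear term is $\xi_{ij}+\Pi(da_{ij}\wedge\,\cdot\,)$. ∎

## 5. A convergent family

**The resolution.** Let $Z\to B$ be a resolution with $Z$ projective. It is the blow-up of a coherent ideal $\mathcal J\subset\mathcal O_B$. Let $Y$ be the functorial resolution of the blow-up of $X$ along $\mathcal J\cdot\mathcal O_X$. Then $Y$ is a compact Kähler manifold, with maps
$$\pi:Y\to X,\qquad g:Y\to Z$$
over $B$. The map $\pi$ is bimeromorphic and $g$ is surjective.

The local flow of a vertical vector field commutes with $f$, so it preserves $\mathcal J\cdot\mathcal O_X$. The field therefore lifts to the blow-up, and then to $Y$. Lifts are unique, so we obtain a Lie algebra homomorphism
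$$\mathcal V^1\to\pi_*T_Y,\qquad v\mapsto\tilde v .$$
Each $\tilde v$ annihilates $g^{-1}\mathcal O_Z$, because it does so on a dense open set. Let $\tilde\kappa:E\to H^1(Y,T_Y)$ be the resulting lift of $\kappa$.

**Proposition 5.1.** *There are a ball $S\subset E$ about $0$, a locally trivial deformation $\mathcal X\to S$ of $X$, and a smooth deformation $\mathcal Y\to S$ of $Y$ with Kodaira–Spencer map $\tilde\kappa$. Moreover $\pi$, $f$ and $g$ extend to maps $\mathcal Y\to\mathcal X$, $\mathcal X\to B\times S$ and $\mathcal Y\to Z\times S$ over $S$.*

*Proof.* Let $S_N$ be the fat point with ring $R/\mathfrak m^{N+1}$. Glue the spaces $U_i\times S_N$ by $\exp(v_{ij})$, and glue the spaces $\pi^{-1}(U_i)\times S_N$ by $\exp(\tilde v_{ij})$. The second gluing satisfies the cocycle condition because lifting is a Lie algebra homomorphism.

This gives compatible deformations of $X$ and $Y$ over all the $S_N$. Those of $X$ are locally trivial. The maps $\pi$, $f$ and $g$ extend to them, since the gluings are compatible with $\pi$ and fix functions pulled back from $B$ and $Z$.

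Let $T$ be the product of the Kuranishi space of $Y$ and the base of the semiuniversal locally trivial deformation of $X$. The latter exists by Flenner–Kosarew [FK87]. Let $\mathcal X_T$ and $\mathcal Y_T$ be the two families over $T$; both are proper and flat. By the existence of relative Douady spaces [Pou69], the functor
$$\operatorname{Hom}_T(\mathcal Y_T,\mathcal X_T)\times_T\operatorname{Hom}_T(\mathcal X_T,B\times T)\times_T\operatorname{Hom}_T(\mathcal Y_T,Z\times T)$$
is represented by a complex space $M$.

By versality, our deformations and maps are induced by compatible morphisms $S_N\to M$, centred at the point $(\pi,f,g)$. These morphisms form a formal solution of the analytic equations defining $M$ near that point. By Artin's approximation theorem [Art68], there is a holomorphic germ $(E,0)\to M$ that agrees with this solution modulo $\mathfrak m^2$.

Pull back the families and the universal maps along this germ. The Kodaira–Spencer map depends only on the family modulo $\mathfrak m^2$, so it is $\tilde\kappa$. ∎

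## 6. A density criterion over a projective base

**Proposition 6.1.** *Let $\mathcal Y\to S$ be a smooth proper family over a ball, whose central fibre $Y$ is connected and Kähler. Let $g:\mathcal Y\to Z$ be a holomorphic map to a projective manifold, with $g_0:Y\to Z$ surjective. Suppose that some nef class $\alpha_0\in H^{1,1}(Y,\mathbb R)$ satisfies*
$$H^2(Y,\mathcal O_Y)=\mathrm{KS}(T_0S)\lrcorner\,\alpha_0+g_0^*H^2(Z,\mathcal O_Z). \tag{6.1}$$
*Then the points with projective fibre are dense in a neighbourhood of $0$.*

*Proof.* Condition (6.1) is open in $\alpha_0$, so it holds for some Kähler class $\alpha$. Shrink $S$ so that all fibres are Kähler, and identify $H^2(Y_s,\mathbb R)$ with $V=H^2(Y,\mathbb R)$.

The map $g_s^*$ on singular cohomology is independent of $s$. It is injective, since $Y$ is Kähler and $g_0$ is surjective. Consequently every $g_s$ is surjective, and the spaces
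$$H^2(Y_s,\mathcal O_{Y_s})/g_s^*H^2(Z,\mathcal O_Z)$$
form a holomorphic vector bundle on $S$. Trivialise it, and define
$$\Phi:S\times V\to\mathbb C^k,\qquad \Phi(s,a)=a_s^{0,2}\bmod g_s^*H^2(Z,\mathcal O_Z).$$
Here $a_s^{p,q}$ denotes the Hodge component of $a$ on $Y_s$.

*Step 1: rational zeros of $\Phi$.* We have $\Phi(0,\alpha)=0$. By Griffiths' formula for the derivative of the period map [Voi02, I, §10.2], the partial derivative $\partial_s\Phi(0,\alpha)$ is induced, up to sign, by $v\mapsto\mathrm{KS}(v)\lrcorner\,\alpha$. It is therefore surjective.

Choose an open neighbourhood $\mathcal N$ of $(0,\alpha)$ on which $\partial_s\Phi$ is surjective and $a_s^{1,1}$ is a Kähler class on $Y_s$. The second condition is open by Kodaira–Spencer stability. Put $\Sigma=\Phi^{-1}(0)\cap\mathcal N$.

The projection $\Sigma\to V$ is a submersion. Hence the points $(s,a)$ with $a$ rational are dense in $\Sigma$. The image of $\Sigma\to S$ contains a neighbourhood of $0$, because $(s,\alpha_s^{1,1})\in\Sigma$ for small $s$. It therefore suffices to prove that $Y_s$ is projective when $(s,a)\in\Sigma$ and $a$ is rational.

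*Step 2: correction by a class from $Z$.* For such a point we have
$$a=\beta+g_s^*\gamma,$$
where $\beta$ is a Kähler class and $\gamma\in H^2(Z,\mathbb R)$ has type $(2,0)+(0,2)$. Let $d=\dim Y-\dim Z$. The Gysin map $g_{s*}$ is defined over $\mathbb Q$ and has Hodge type $(-d,-d)$. The projection formula gives
$$c:=g_{s*}(a^d)=g_{s*}(\beta^d)\in\mathbb Q_{>0},\qquad g_{s*}(a^{d+1})=g_{s*}(\beta^{d+1})+(d+1)c\,\gamma .$$
Thus the class
$$b=\frac{g_{s*}(a^{d+1})}{(d+1)c}$$
is rational, and $b-\gamma$ has type $(1,1)$.

Choose an ample class $\ell$ on $Z$ so large that $\ell-b+\gamma$ is Kähler. Then
$$a+g_s^*(\ell-b)=\beta+g_s^*(\ell-b+\gamma).$$
The left side is rational and the right side is Kähler. By Kodaira's embedding theorem, $Y_s$ is projective. ∎

## 7. Proofs of the main results

**Proof of Theorem A.** Take the families of Proposition 5.1. They satisfy assertion (1).

Since $X$ has rational singularities, $\pi^*:H^2(X,\mathcal O_X)\to H^2(Y,\mathcal O_Y)$ is an isomorphism. For every cocycle $(v_{ij})$ of $\mathcal V^1$ we have
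$$\tilde v_{ij}(\pi^*\theta_{jk})=\pi^*\big(v_{ij}(\theta_{jk})\big).$$
Also $\pi^*f^*H^2(B,\mathcal O_B)\subset g^*H^2(Z,\mathcal O_Z)$, since $f\circ\pi$ factors through $g$. So Corollary 3.4 gives (6.1) for the nef class $\alpha_0=[\pi^*\omega]$. By Proposition 6.1, after shrinking $S$, the manifold $Y_s$ is projective for a dense set of $s$.

It remains to treat $X_s$. For small $s$ it is connected, and by local triviality it is normal with rational singularities. The map $Y_s\to X_s$ has rank $n$ at some point, so it is surjective. If $Y_s$ is projective, then $X_s$ is therefore Moishezon.

We conclude with two results of Namikawa.

* Small flat deformations of a normal compact Kähler space with rational singularities are Kähler [Nam01, Proposition 5].
* A Kähler Moishezon space with rational singularities is projective [Nam02].

So, after shrinking $S$ once more, $X_s$ is projective whenever $Y_s$ is. This proves (2). ∎

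**Proof of Corollary B.** For (1), apply Theorem A to the good minimal model and take the manifold $Y$.

For (2), choose $m\ge2$ such that $mK_X$ is globally generated. Its general section has smooth, possibly empty, zero divisor. Levine's theorem [Lev83] then says that $h^0(X_t,mK_{X_t})$ is constant near $0$ in every deformation of $X$ over a disc. By analytic semicontinuity and curve selection, it is constant near $0$ on the reduced Kuranishi space. By Grauert's theorem, sections of $mK_X$ extend. So every sufficiently close fibre $X_t$ is Kähler and has $mK_{X_t}$ globally generated.

By Theorem A, each such $X_t$ has an algebraic approximation. The Kuranishi family is complete at all points near $0$, so each such $t$ lies in the closure of the set of points with projective fibre. The last assertion follows from Ehresmann's theorem. ∎

**Proof of Corollary C.** Li–Rao deduce two statements from (GZD) [LR26, §2.2 and Theorem 1.4]:

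* if $(X,\Delta)$ is a compact Kähler klt pair and $K_X+\Delta$ is nef, then $K_X+\Delta$ is semiample;
* a compact Kähler manifold with pseudoeffective canonical class is bimeromorphic to a terminal compact Kähler space with semiample canonical class.

The first statement and Theorem A give (1).

By Ou's theorem [Ou25], a non-uniruled compact Kähler manifold has pseudoeffective canonical class. So the second statement and Corollary B give (2).

A compact Kähler manifold without rational curves has nef canonical class, by the cone theorem [HX26, Theorem 1.3]. So (1) applies to it. An aspherical Kähler manifold has no rational curves, since a rational curve has positive area and hence gives a nonzero element of $\pi_2$. This proves (3). ∎

**Remark 7.1 (the klt hypothesis is sharp).** Theorem A fails for log canonical pairs. Voisin's example [Voi06] is a resolution of a quotient
$$Q=\Big(\mathbb P(P\oplus P^{-1})\times_{T\times\widehat T}\mathbb P(P_\phi\oplus P_\phi^{-1})\Big)\big/(\mathbb Z/2)^2,$$
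where $P$ and $P_\phi$ are line bundles on a torus $T\times\widehat T$. The group acts freely in codimension one and preserves the fibrewise toric boundary. That boundary is a simple normal crossing anticanonical divisor. Its image $\Delta_Q$ gives a compact Kähler log canonical pair with $K_Q+\Delta_Q\sim_{\mathbb Q}0$. By Voisin's theorem, no resolution of $Q$ deforms to a projective manifold.

## References

[Art68] M. Artin, *On the solutions of analytic equations*, Invent. Math. 5 (1968).

[BGL22] B. Bakker, H. Guenancia, C. Lehn, *Algebraic approximation and the decomposition theorem for Kähler Calabi–Yau varieties*, Invent. Math. 228 (2022).

[Buc06] N. Buchdahl, *Algebraic deformations of compact Kähler surfaces*, Math. Z. 253 (2006).

[Cao15] J. Cao, *On the approximation of Kähler manifolds by algebraic varieties*, Math. Ann. 363 (2015).

[CHL19] B. Claudon, A. Höring, H.-Y. Lin, *The fundamental group of compact Kähler threefolds*, Geom. Topol. 23 (2019).

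[Del74] P. Deligne, *Théorie de Hodge III*, Publ. Math. IHÉS 44 (1974).

[Dem] J.-P. Demailly, *Complex analytic and differential geometry*, online book.

[DH23] O. Das, C. Hacon, *On the minimal model program for Kähler 3-folds*, arXiv:2306.11708.

[FK87] H. Flenner, S. Kosarew, *On locally trivial deformations*, Publ. RIMS 23 (1987).

[FM12] D. Fiorenza, M. Manetti, *Formality of Koszul brackets and deformations of holomorphic Poisson manifolds*, Homology Homotopy Appl. 14 (2012).

[Fuj22] O. Fujino, *Minimal model program for projective morphisms between complex analytic spaces*, arXiv:2201.11315.

[GKK10] D. Greb, S. Kebekus, S. Kovács, *Extension theorems for differential forms and Bogomolov–Sommese vanishing on log canonical varieties*, Compos. Math. 146 (2010).

[Gra18] P. Graf, *Algebraic approximation of Kähler threefolds of Kodaira dimension zero*, Math. Ann. 371 (2018).

[Hit12] N. Hitchin, *Deformations of holomorphic Poisson manifolds*, Mosc. Math. J. 12 (2012).

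[HP16] A. Höring, T. Peternell, *Minimal models for Kähler threefolds*, Invent. Math. 203 (2016).

[HP18] A. Höring, T. Peternell, *Bimeromorphic geometry of Kähler threefolds*, arXiv:1701.01653.

[HP24] A. Höring, T. Peternell, *A contraction theorem for divisors fibering over a curve*, arXiv preprint, September 2024.

[HX26] C. Hacon, L. Xie, *On the Kähler MMP and the transcendental base-point-free theorem*, arXiv:2607.24986.

[KM98] J. Kollár, S. Mori, *Birational geometry of algebraic varieties*, Cambridge Univ. Press, 1998.

[Kod63] K. Kodaira, *On compact analytic surfaces II, III*, Ann. of Math. 77, 78 (1963).

[Kol07] J. Kollár, *Lectures on resolution of singularities*, Princeton Univ. Press, 2007.

[Kos85] J.-L. Koszul, *Crochet de Schouten–Nijenhuis et cohomologie*, Astérisque, hors série (1985).

[KS21] S. Kebekus, C. Schnell, *Extending holomorphic forms from the regular locus of a complex space to a resolution of singularities*, J. Amer. Math. Soc. 34 (2021).

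[Lev83] M. Levine, *Pluri-canonical divisors on Kähler manifolds*, Invent. Math. 74 (1983).

[Lin16] H.-Y. Lin, *Algebraic approximations of fibrations in abelian varieties over a curve*, arXiv:1612.09271.

[Lin17] H.-Y. Lin, *Algebraic approximations of compact Kähler threefolds*, arXiv:1710.01083.

[Lin18] H.-Y. Lin, *Algebraic approximations of compact Kähler manifolds of algebraic codimension 1*, arXiv:1809.03344.

[LR26] Y. Li, S. Rao, *Invariance of plurigenera under the good Zariski decomposition assumption*, arXiv:2611.36175.

[Nam01] Y. Namikawa, *Extension of 2-forms and symplectic varieties*, J. Reine Angew. Math. 539 (2001).

[Nam02] Y. Namikawa, *Projectivity criterion of Moishezon spaces and density of projective symplectic varieties*, Internat. J. Math. 13 (2002).

[OAI26] OpenAI, preprints on log abundance for compact Kähler spaces and on orbifold and logarithmic Iitaka subadditivity, 2026, as cited in [LR26].

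[Ou25] W. Ou, *A characterization of uniruled compact Kähler manifolds*, arXiv preprint, 2025.

[Pou69] G. Pourcin, *Théorème de Douady au-dessus de S*, Ann. Scuola Norm. Sup. Pisa 23 (1969).

[PR26] *Projective realizations of Kähler groups*, arXiv:2611.39577.

[Tak95] K. Takegoshi, *Higher direct images of canonical sheaves tensorized with semi-positive vector bundles by proper Kähler morphisms*, Math. Ann. 303 (1995).

[Var89] J. Varouchas, *Kähler spaces and proper open morphisms*, Math. Ann. 283 (1989).

[Voi02] C. Voisin, *Hodge theory and complex algebraic geometry I, II*, Cambridge Univ. Press, 2002, 2003.

[Voi04] C. Voisin, *On the homotopy types of compact Kähler and complex projective manifolds*, Invent. Math. 157 (2004).

[Voi06] C. Voisin, *On the homotopy types of Kähler manifolds and the birational Kodaira problem*, J. Differential Geom. 72 (2006).
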